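\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,booktabs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\setlist{itemsep=3pt,topsep=5pt}
\title{Randomized Online Transportation Without the Embedding Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}
\begin{abstract}
In Online Transportation, each arriving request must be sent, at once and for good, to one of $m$ capacitated garages in a metric space. The cost is the total distance. Every deterministic algorithm has competitive ratio at least $2m-1$ in the worst case. For randomized algorithms the conjectured ratio is $O(\log m)$, and the best published bound is $O(\log^2m)$. That bound multiplies two losses: the distortion of a tree embedding and the competitive ratio on the tree.

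We give a randomized algorithm that avoids this product. For arbitrary capacities its ratio is $O(\Lambda)$, where $\Lambda$ is the sum, over dyadic scales, of the doubling dimension of the garage set at that scale. This yields the conjectured $O(\log m)$ bound on every vertex-transitive graph and every bounded-degree expander, with garages at any polynomial fraction of the vertices. The bound is tight on hypercubes and expanders, where tree embeddings alone lose a logarithmic factor. On an arbitrary metric, the same algorithm with different search radii has ratio $O(\log m\,(\log\log m)^2)$. We do not prove the $O(\log m)$ bound for all metrics.
\end{abstract}

\section{Introduction}

A parking service that fills the nearest garage now may force a later driver to travel far. An adversary who can predict the service can cause this repeatedly, by requesting whichever garage was just filled. Random choices protect against such an adversary. This paper studies how much protection they give.

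Let $(X,d)$ be a metric space, and let $G\subseteq X$ be a known set of $m$ garages with positive integer capacities. We call each unit of capacity a \emph{space}. Requests $x_1,\dots,x_N\in X$ arrive in order, where $N$ is at most the number of spaces. Each request must immediately and irrevocably receive an unused space, at a cost equal to its distance from that space. Write $\ALG$ for the total online cost and $\OPT$ for the offline minimum. A randomized algorithm has ratio $\rho$ if $\E[\ALG]\le\rho\OPT$ for every request sequence fixed in advance. We want bounds that do not depend on $N$ or on the capacities.

Our main bound uses the following parameter. For $k\in\mathbb Z$, let $n_k$ be the least integer such that every subset of $G$ of diameter at most $2^k$ splits into at most $n_k$ parts of diameter at most $2^{k-1}$. Put
\begin{equation}\label{eq:Lambda}
 \lambda_k=\ln n_k,\qquad \Lambda=\sum_{k\in\mathbb Z}\lambda_k .
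\end{equation}
Thus $\lambda_k$ is the doubling dimension at scale $2^k$, in natural units. Splitting $G$ repeatedly down to single points shows that $\Lambda\ge\ln m$.

\subsection{Progress on the problem}

With unit capacities the problem is Online Metric Matching, whose deterministic ratio is exactly $2m-1$~\cite{kp93,kmv94}. Linear deterministic bounds for general capacities were obtained by Harada and Itoh~\cite{hi25}, Arndt, Moseley, Pruhs, and Uetz~\cite{ampu26}, Seth, Das, and Raghvendra~\cite{sdr26}, and Jeang~\cite{j26}. Jeang's ratio of about $5.64m$ was the starting point for this work.

Going below a linear ratio requires randomization. Kalyanasundaram and Pruhs~\cite{kp98} asked for the optimal randomized ratio and conjectured a logarithmic bound for matching. The lower bound is $\Omega(\log m)$, already on a uniform metric~\cite{mnp06}. The first polylogarithmic algorithms are due to Meyerson, Nanavati, and Poplawski~\cite{mnp06} and to Csaba and Pluh\'ar~\cite{cp08}. Bansal, Buchbinder, Gupta, and Naor~\cite{bbgn14} reached $O(\log^2m)$. That bound was extended to arbitrary capacities by Kalyanasundaram, Pruhs, and Stein~\cite{kps23}; see also Gor, Roy, and Varadarajan~\cite{grv26}. Gupta and Lewi~\cite{gl12} proved $O(\log m)$ for matching in metrics of constant doubling dimension.

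All of these randomized bounds for general or doubling metrics pass through a random tree and pay its distortion as a factor. We use a random tree only to limit how far certain moves can go. The searches for free capacity take place in balls of the original metric.

\begin{center}\small
\begin{tabular}{@{}lll@{}}
\toprule
Randomized algorithm & Garage set & Ratio\\
\midrule
Bansal et al.; Kalyanasundaram et al.~\cite{bbgn14,kps23} & arbitrary & $O(\log^2m)$\\
Gupta--Lewi~\cite{gl12}, unit capacities & constant dimension & $O(\log m)$\\
Theorem~\ref{thm:main} & arbitrary & $O(\Lambda)$\\
Corollary~\ref{cor:graphs} & vertex-transitive graph, expander & $O(\log m)$\\
Theorem~\ref{thm:general} & arbitrary & $O(\log m\,(\log\log m)^2)$\\
\bottomrule
\end{tabular}
\end{center}

The class covered by Corollary~\ref{cor:graphs} allows doubling dimension $\Theta(\log m)$ and any number of scales. It does not contain all metrics, since $\Lambda$ can be much larger than $\log m$ when the geometry varies from place to place. The conjecture therefore remains open in general.

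Section~\ref{sec:overview} describes the ideas, Section~\ref{sec:description} gives the algorithm, and Section~\ref{sec:analysis} contains the proofs.

\subsection{Related work}

Several ingredients come from earlier work. Virtual cars that may be reassigned appear in~\cite{bbgn14,ampu26,j26}, and organizing them by geometric levels is common to those papers. The monotonicity of optimal matchings under arrivals underlies the algorithms of~\cite{kp93,kmv94}. We use it for a family of matchings with rejection penalties. Dual prices are central to Robust Matching~\cite{r16}; we use them only in the analysis. Our searches use the exponential perturbations of Kalai and Vempala~\cite{kv05}, applied at several scales, together with Shapley's substitutes inequality for assignments~\cite{s62}. Favoring nearby reassignments is also the theme of~\cite{grv26}, on trees. The counting in Lemma~\ref{lem:marked} is a standard union bound weighted by description length.

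Apart from linear programming duality, the only result we use without proof is the following theorem of Fakcharoenphol, Rao, and Talwar~\cite{frt04}. Every $m$-point metric $d$ admits a random ultrametric $u$ such that, for all $x,y$,
\begin{equation}\label{eq:frt}
 u(x,y)\ge d(x,y)\ \text{ always},\qquad \E[u(x,y)]\le O(\log m)\,d(x,y).
\end{equation}

\section{Proof Overview}\label{sec:overview}

\subsection{Why virtual moves are valid}

We design a process in which cars may be moved at any time, paying the distance they travel. The real algorithm sends each request to a space that is occupied in this process but not yet really used. By the triangle inequality, a suitable choice of that space costs no more in total than the virtual moves do (Lemma~\ref{lem:implementation}).

\subsection{Terminology: levels, scouts, and reservations}

\begin{description}[leftmargin=0pt]
\item[Guide.] For each level $\ell$ we maintain an optimal matching of the requests seen so far, in which a request may be rejected for a penalty $D_\ell=16^\ell$. These matchings form the guide. They are nested in $\ell$.
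\item[Live and owned spaces.] A space is live at level $\ell$ if the matching of level $\ell-1$ does not use it. A live space is owned by level $\ell$ if the matching of level $\ell$ does use it. Level $\ell$ has as many cars as it owns spaces.
\item[Scout.] A scout holds a randomly chosen live space in a fixed ball, and moves when it loses that space. A car can park by following a scout.
\item[Phase.] A phase sends scouts to balls around some owned spaces. It fails when these balls have too few usable spaces. The exhausted balls are then retired, and their remaining live spaces are marked.
\item[Reservation.] Each level reserves at least half of the spaces, in expectation, for its own scouts. Scouts of higher levels may take such a space, but they pay a surcharge for it.
\end{description}

\subsection{Algorithm overview and the main proof ideas}

The guide measures costs by $c=Ld+u$, where $L$ is the parameter $\Lambda$ or $\ln m$. The two terms add, so the optimal $c$-cost is $O(L)\OPT$ in expectation. Each car can afford $O(D_\ell)$ at every level $\ell$ that it reaches. Because of the term $u$, this budget pays for a constant number of arbitrary moves within the car's cluster.

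Placing the cars on the owned spaces would be feasible but expensive, since the adversary can predict those spaces. Cars therefore follow scouts, each of which costs $O(D_\ell)$. A car sits directly on an owned space only if that space is marked, and each marked space serves in this way once.

Two counting problems remain. The first is to bound the number of failed phases. An owned space is either close to a rejected request or lies at the end of a long augmenting path. In the second case, a comparable length of the offline solution must be nearby. A failed phase retires that neighborhood, so the same length is never charged twice at the same level and radius. The charges over all levels add up to $O(\Lambda)$ per unit length.

The second problem is interference between levels. Higher levels choose first, and they could occupy every space in a lower ball. The lower phase would then fail with many spaces to mark. Reservations prevent this. Higher scouts seldom take reserved spaces, and a ball that has run out of reserved spaces has few live spaces of any kind.

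\section{Algorithm Description}\label{sec:description}

The case $m=1$ is trivial, so let $m\ge2$. Scale distances by a power of two so that distinct garages are at distance at least $2$. This does not change $\Lambda$. Fix a parameter $L\ge\max\{1,\ln m\}$ and an ordering of the spaces. Let $g_t$ be a garage nearest to $x_t$. Until the final assignment step, we treat request $t$ as located at $g_t$.

A request or a space is identified with its garage whenever we measure distances. For $J\subseteq G$, let $B(J,r)$ be the set of garages within $d$-distance $r$ of $J$.

\subsection{The clusters and the guide}

Sample an ultrametric $u$ on $G$ as in~\eqref{eq:frt}, and define the metric
\[
 c=Ld+u .
\]
Put $D_\ell=16^\ell$ for $0\le\ell\le H$, where $D_H$ exceeds the number of spaces times the largest value of $c$. The \emph{clusters} of level $\ell$ are the classes of the equivalence relation $u(x,y)\le D_\ell$. They are nested, and they have $d$-diameter at most $D_\ell$.

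After $t$ arrivals, let $M_\ell(t)$ be the matching of requests to spaces that minimizes
\[
 (\text{total $c$-cost})+D_\ell\cdot(\text{number of unmatched requests}).
\]
Break ties by a fixed lexicographic perturbation of the request--space costs, so that distinct matchings have distinct values. Let $E_\ell(t)$ be the set of unmatched requests and $F_\ell(t)$ the set of unused spaces. For $\ell\ge1$, the spaces of $F_{\ell-1}(t)$ are \emph{live} at level $\ell$. The spaces of
\[
 O_\ell(t)=F_{\ell-1}(t)\setminus F_\ell(t)
\]
are \emph{owned} by level $\ell$. Level $0$ owns the spaces used by $M_0(t)$.

\subsection{The search sets}\label{sec:sets}

For each level $\ell\ge1$, every garage $j$ has a radius $r_\ell(j)$ and a \emph{search set}
\[
 S_\ell(j)=\{j'\in G:\ r_\ell(j')=r_\ell(j),\ d(j,j')\le6r_\ell(j)\}.
\]
For a garage $x$, let $\cR_\ell(x)$ be the set of values $r<D_\ell$ such that some garage $j$ has $r_\ell(j)=r$ and $d(x,j)\le3r$. The radii are \emph{$\kappa$-admissible} if the following conditions hold.

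\begin{enumerate}[label=(R\arabic*)]
\item Level $\ell$ uses at most $\kappa$ distinct radii, each at least $D_\ell/L$.
\item For every garage $x$, we have $\sum_{\ell\ge1}\sum_{r\in\cR_\ell(x)}D_\ell/r\le100\,\kappa L$.
\item Every $S=S_\ell(j)$ has partitions $\cP_1,\dots,\cP_h$, the last into single garages, and numbers $\tau_1,\dots,\tau_h>0$ such that
\[
 \sum_{k=1}^h\frac{\Delta_{k-1}}{\tau_k}\le100,\qquad
 \sum_{k=1}^h\tau_k\ln|\cP_k|\le100\,D_\ell .
\]
Here $\Delta_0$ is the diameter of $S$, and $\Delta_k$ is the largest diameter of a part of $\cP_k$.
\end{enumerate}
Sections~\ref{sec:uniform} and~\ref{sec:nonuniform} construct admissible radii from the garage locations alone.

\subsection{Reservations, phases, and scouts}\label{sec:phases}

For every space $y$ and all levels $1\le\ell<\ell'\le H$, draw an independent bit $\omega(y,\ell,\ell')$. It is \emph{open} with probability $2^{-(\ell'-\ell)-1}$ and \emph{shut} otherwise. The space $y$ is \emph{reserved for $\ell$} if $\omega(y,\ell,\ell')$ is shut for all $\ell'>\ell$. This has probability at least $1/2$. The \emph{surcharge} of $y$ at level $\ell'$ is
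\[
 \pi_{\ell'}(y)=\sum_{\ell<\ell':\ \omega(y,\ell,\ell')\text{ shut}}2^{-(\ell'-\ell)}D_{\ell'}\ <\ D_{\ell'} .
\]

After each arrival, update the guide and then process the levels $H,H-1,\dots,1$ in that order. Each cluster $v$ of level $\ell$ keeps a growing set $R\subseteq v$ of \emph{retired} garages, initially empty. A space is \emph{claimed} by a level once that level has marked it or one of its scouts has held it. A space in $v$ is \emph{usable} at level $\ell$ if it is live, is reserved for $\ell$, has not been claimed by a higher level, and is not at a retired garage.

Let $n(t)$ be the number of spaces of $O_\ell(t)$ located in $v\setminus R$. The cluster applies the first applicable rule below, repeatedly, until none applies.

\begin{enumerate}[label=\arabic*.]
\item \textbf{Start.} Suppose that no phase is running and $n(t)\ge1$. Start a phase whose \emph{size} $q$ is the largest power of two not exceeding $n(t)$. Find the earliest time $t'\le t$ at which $O_\ell(t')$ has at least $q$ spaces in $v\setminus R$, using the current set $R$. The first $q$ of these spaces form the \emph{snapshot}. Create eight scouts for each snapshot space $j$. They may use the usable spaces in $S_\ell(j)\cap v$.
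\item \textbf{Abandon.} If a phase of size $q$ is running and $n(t)\ge2q$, end it.
\item \textbf{Fail.} Suppose that a phase of size $q$ is running and a maximum-cardinality matching of its scouts to spaces they may use has fewer than $4q$ edges. Choose such a matching by a fixed rule. Let $I$ be the set of snapshot spaces with an unmatched scout. Add $\bigcup_{j\in I}S_\ell(j)\cap v$ to $R$, \emph{mark} every live space at the newly retired garages, and end the phase.
\end{enumerate}

In a failure, $|I|>q/2$. Thus $R$ grows, and the loop terminates.

When the loop stops with a phase running, its scouts choose their spaces as follows. At its creation, scout $i$ draws a standard exponential variable $X_{i,k,P}$ for each part $P$ of each partition $\cP_k$ of its search set. We use the value $0$ instead when $|\cP_k|=1$. The scout also draws $U_{i,y}$ uniformly from $[0,D_\ell]$ for each space $y$. All draws are independent. Its \emph{score} for $y$ is
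\begin{equation}\label{eq:score}
 \pi_\ell(y)+U_{i,y}-\sum_k\tau_kX_{i,k,\cP_k(y)},
\end{equation}
where $\cP_k(y)$ is the part containing $y$. An unmatched scout has score $3D_\ell$. The scouts hold the matching of minimum total score, which is almost surely unique.

\subsection{The virtual cars and actual assignments}

Each request creates a car of level $0$ at $g_t$. Whenever $|E_\ell(t)\cap v|$ increases for a cluster $v$ of level $\ell$, promote that many cars of $v$ from level $\ell$ to level $\ell+1$, chosen arbitrarily. The cars remaining at level $0$ occupy the spaces owned by level $0$ at their own garages.

For $\ell\ge1$, the \emph{seats} of a cluster are its owned spaces at retired garages, together with its scouts that currently hold a space. A car keeps its seat as long as the seat exists and the car is not promoted. If the seat is a scout, the car moves with it. A car without a seat moves to any vacant seat of its level in its cluster.

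Let $V_t$ be the set of spaces occupied by cars after step $t$, and let $A_{t-1}$ be the set of spaces actually used before that step. Compute a minimum $d$-cost perfect matching between $A_{t-1}+g_t$ and $V_t$ that matches each space of $A_{t-1}\cap V_t$ to itself. The actual algorithm assigns $x_t$ to the partner of $g_t$.

\section{Algorithm Analysis}\label{sec:analysis}

All constants hidden by $O(\cdot)$ are absolute.

\subsection{The main guarantees}

\begin{theorem}\label{thm:main}
For every set of garages and all capacities, there is a randomized online algorithm with $\E[\ALG]\le O(\Lambda)\OPT$.
\end{theorem}

\begin{corollary}\label{cor:graphs}
Let the garages be any subset of a finite metric space $Y$. The ratio is $O(\log|Y|)$ in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item Balls of equal radius in $Y$ have equal size. This includes every vertex-transitive graph.
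\item $Y$ is an unweighted graph of bounded degree and diameter $O(\log|Y|)$. This includes every bounded-degree expander.
\end{enumerate}
In particular, the ratio is $O(\log m)$ whenever $m\ge|Y|^{\Omega(1)}$. For hypercubes and for every graph in \textup{(b)}, some choice of garages forces ratio $\Omega(\log|Y|)$.
\end{corollary}

\begin{theorem}\label{thm:general}
For every set of $m\ge3$ garages and all capacities, there is a randomized online algorithm with $\E[\ALG]\le O(\log m\,(\log\log m)^2)\OPT$.
\end{theorem}

Both theorems follow from one statement, with different choices of radii.

\begin{theorem}[Cost for admissible radii]\label{thm:radii}
With $\kappa$-admissible radii, the algorithm of Section~\ref{sec:description} satisfies $\E[\ALG]\le O(\kappa L)\OPT$.
\end{theorem}

Fix an optimal assignment $x_t\mapsto y_t^*$, and put
\[
 w_t=c(g_t,y_t^*),\qquad W=\sum_tw_t,\qquad \nu(A)=\sum_{t:\,g_t\in A}w_t\quad(A\subseteq G).
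\]
Since $d(g_t,y^*_t)\le2d(x_t,y^*_t)$, inequality~\eqref{eq:frt} gives
\begin{equation}\label{eq:W}
 \E[W]\le O(L)\OPT .
\end{equation}
Until the proof of Theorem~\ref{thm:radii}, we fix $u$. The guide is then deterministic. We write $E_\ell$ for the final set $E_\ell(N)$.

\subsection{Properties of the guide}

\begin{lemma}[Nesting and budgets]\label{lem:guide}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item As $t$ increases, $F_\ell(t)$ shrinks and $E_\ell(t)$ grows.
\item The symmetric difference of $M_{\ell-1}(t)$ and $M_\ell(t)$ consists of disjoint paths, each joining a request of $E_{\ell-1}(t)$ to a space of $O_\ell(t)$. In particular, $F_\ell(t)\subseteq F_{\ell-1}(t)$.
\item Every edge of $M_\ell(t)$ lies in a cluster of level $\ell$ and has $d$-length at most $D_\ell/L$. For $\ell\ge1$ and each such cluster $v$,
\[
 |O_\ell(t)\cap v|=|E_{\ell-1}(t)\cap v|-|E_\ell(t)\cap v|.
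\]
\item $E_H=\emptyset$, and $\sum_{\ell\ge1}D_\ell|E_{\ell-1}|\le18W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider two optimal matchings and a component of their symmetric difference. If switching the component is feasible in both problems and changes the two objectives by opposite amounts, then one of the matchings is not optimal.

When a request is added, this rules out every component that avoids the new request. What remains is at most one path from that request. It ends at a newly used space or at a newly unmatched request. This proves (a).

For (b), the same argument rules out components on which the two matchings have equally many edges. Suppose that $M_{\ell-1}$ has one more edge than $M_\ell$ on some component, and exceeds it in cost there by $z$. Optimality gives $z\le D_{\ell-1}$ and $z\ge D_\ell$, which is impossible.

An edge of $M_\ell$ has $c$-cost at most $D_\ell$, since otherwise deleting it helps. This and (b) prove (c).

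The choice of $D_H$ gives $E_H=\emptyset$. Let $\Phi_\ell$ be the final optimal value at level $\ell$, and set $\Phi_{-1}=D_{-1}=0$. Evaluating $M_\ell(N)$ with the smaller penalty gives $\Phi_\ell-\Phi_{\ell-1}\ge(D_\ell-D_{\ell-1})|E_\ell|$. Since $\Phi_H\le W$, summation gives $\sum_\ell D_\ell|E_\ell|\le\frac{16}{15}W$, and (d) follows.
\end{proof}

\subsection{Feasibility and the implementation bound}

Let $T_\ell$ be the total size of all phases at level $\ell$. Let $Z_\ell$ be the number of spaces marked at that level, and let $Y_\ell$ be the total distance traveled by its scouts between held spaces.

\begin{lemma}[Feasibility and cost]\label{lem:implementation}
The algorithm is well defined and respects all capacities. Moreover,
\[
 \ALG\le\OPT+\sum_{\ell\ge1}\Bigl(Y_\ell+D_\ell\bigl(|E_{\ell-1}|+8T_\ell+Z_\ell\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
\emph{There are enough seats.} The edges of $M_0$ have length zero. By this and Lemma~\ref{lem:guide}(c), a cluster $v$ of level $\ell$ has exactly $|O_\ell(t)\cap v|$ cars. All but $n(t)$ of the owned spaces are seats. If $n(t)\ge1$, a phase of size $q$ is running with $n(t)<2q$, and its scouts have a matching of size at least $4q$. Every score in~\eqref{eq:score} is below $3D_\ell$, so the matching they hold is maximal. It therefore has at least $2q$ edges.

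\emph{Seats use distinct spaces.} Within a cluster, scouts avoid retired garages. Now compare levels $\ell<\ell'$. Every seat of level $\ell'$ is live at that level, so it is not owned by level $\ell$. It is also claimed by level $\ell'$. Indeed, an owned space at a retired garage was live when the garage was retired, and was marked then. Hence no scout of level $\ell$ holds it.

\emph{Virtual cost.} A car that takes a new seat moves within its cluster and pays at most $D_\ell$. This happens only when the car enters the level or its seat disappears. During a phase the usable set only shrinks. Removing a space changes the scouts' matching along a single alternating path from that space, so an unmatched scout stays unmatched. Each scout thus ceases to be a seat at most once. A marked space is a seat during at most one time interval, by Lemma~\ref{lem:guide}(a). The sum in the statement therefore bounds the total virtual movement.

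\emph{Actual cost.} Let $\mu(\cdot,\cdot)$ denote the minimum $d$-cost of a perfect matching, and let $\sigma_t$ be the virtual movement in step $t$. The triangle inequality gives
\[
 \mu(A_{t-1}+g_t,V_t)\le\mu(A_{t-1},V_{t-1})+\sigma_t .
\]
It also shows that some minimum matching fixes every common space. The partner $y$ of $g_t$ is then actually unused, and
\[
 d(g_t,y)+\mu(A_t,V_t)\le\mu(A_{t-1},V_{t-1})+\sigma_t .
\]
Sum over $t$ and use $\sum_td(x_t,g_t)\le\OPT$.
\end{proof}

\subsection{Counting the phases}

\begin{lemma}[Owned spaces have offline cost nearby]\label{lem:density}
Let $v$ be a cluster of level $\ell\ge1$. Let $J\subseteq O_\ell(t)\cap v$ and $r\ge D_\ell/L$. Then
\[
 |J|\le|E_{\ell-1}\cap B(J,r)\cap v|+\frac4{Lr}\,\nu\bigl(B(J,3r)\cap v\bigr).
\]
If $r\ge D_\ell$, the second term can be omitted.
\end{lemma}

\begin{proof}
Put $A=B(J,2r)\cap v$. Let $M$ be $M_{\ell-1}(t)$ or $M_\ell(t)$, and let $D\le D_\ell$ be its penalty. We first show that
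\begin{equation}\label{eq:local}
 \text{the edges of $M$ with both ends in $A$ have total $c$-cost at most }2\nu\bigl(B(J,3r)\cap v\bigr).
\end{equation}

Duality provides numbers $a_i\le D$ for the requests and $b_y\ge0$ for the spaces, with $a_i-b_y\le c(g_i,y)$. Equality holds on the edges of $M$, and $b_y=0$ on unused spaces. Define
\[
 p(x)=\min\Bigl\{D,\ \min_y\bigl(b_y+c(x,y)\bigr)\Bigr\},\qquad
 \psi(x)=\max\{0,\ p(x)-c(x,A)\}.
\]
The function $p$ is $1$-Lipschitz for $c$, and it satisfies $p(g_i)\ge a_i$ and $0\le p(y)\le b_y$. It therefore vanishes at unused spaces, and $p(g_i)-p(y)=c(g_i,y)$ on every edge of $M$. It follows that $\psi(g_i)-\psi(y)\ge0$ on every edge of $M$. This difference equals $c(g_i,y)$ when both ends are in $A$.

The function $\psi$ is nonnegative and vanishes at unused spaces. Hence
\[
 \sum_{(i,y)\in M}\bigl(\psi(g_i)-\psi(y)\bigr)
 \le\sum_{i\le t}\psi(g_i)-\sum_{\text{all }y}\psi(y)
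 \le\sum_{i\le t}\bigl(\psi(g_i)-\psi(y_i^*)\bigr).
\]
Each term on the right is at most $2w_i$, and it can be positive only if $c(g_i,A)<D_\ell$. In that case $g_i\in v$ and $d(g_i,A)<D_\ell/L\le r$. This proves~\eqref{eq:local}.

By Lemma~\ref{lem:guide}, the spaces of $J$ are the ends of disjoint paths in $v$, which start at requests of $E_{\ell-1}$. The first term of the bound counts the paths that start in $B(J,r)$. If $r\ge D_\ell$, all paths do. Follow any other path from its end $y$ until the distance from $y$ first exceeds $r$. Its edges have length at most $r$, so this portion stays in $A$. Its $c$-cost is at least $Lr$. Applying~\eqref{eq:local} to both matchings bounds the number of these paths by the second term.
\end{proof}

\begin{lemma}[Total phase size]\label{lem:phases}
For every outcome of the random choices, $\sum_{\ell\ge1}D_\ell T_\ell\le O(\kappa)W$.
\end{lemma}

\begin{proof}
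Fix a cluster $v$ of level $\ell$. An abandoned phase is followed immediately by one of at least twice its size. The total size is therefore at most twice the total size of the failed phases and the phase, if any, still running at the end. That last phase has size at most $|E_{\ell-1}\cap v|$.

A failed phase has size less than $2|I|$. Let $I_r$ consist of the spaces of $I$ whose radius is $r$. They were all owned at one time $t'$, so Lemma~\ref{lem:density} applies to $I_r$. Snapshots avoid retired garages. Thus the sets $I_r$ of two different failed phases in $v$ are more than $6r$ apart, and their $3r$-neighborhoods are disjoint. Summing over phases, radii, and clusters gives
\[
 T_\ell\le O\Bigl(\kappa|E_{\ell-1}|+\frac1L\sum_tw_t\sum_{r\in\cR_\ell(g_t)}\frac1r\Bigr),
\]
where we used (R1). Multiply by $D_\ell$, sum over $\ell$, and apply Lemma~\ref{lem:guide}(d) and (R2).
\end{proof}

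\subsection{Bounding the travel and claims of scouts}

Call a random choice \emph{above $\ell$} if it was drawn by a scout of a higher level, or if it is a bit $\omega(y,\cdot,\ell')$ with $\ell'>\ell$. The choices above $\ell$ determine which spaces are reserved for $\ell$ and which are claimed by higher levels. The three phase rules do not refer to scores. Hence these choices determine all phases at level $\ell$ and their usable sets. In particular, the phases are independent of their own scouts' draws and of the bits $\omega(\cdot,\cdot,\ell)$.

\begin{lemma}[Scouts]\label{lem:scouts}
Condition on the choices above $\ell$, and consider a phase of size $q$ at level $\ell$.
\begin{enumerate}[label=(\alph*)]
\item The expected total travel of its scouts is $O(qD_\ell)$.
\item For $1\le s<\ell$, the expected number of spaces $y$ that its scouts ever hold and for which $\omega(y,\ell-s,\ell)$ is shut is $O(4^sq)$.
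\end{enumerate}
\end{lemma}

\begin{proof}
Write $D=D_\ell$. Refine the fixed sequence of usable sets so that one space is removed at a time, and extend it until no space remains. This can only increase both quantities.

The expected maximum of $n\ge2$ standard exponentials is at most $1+\ln n\le3\ln n$. By (R3), each scout $i$ therefore satisfies
\begin{equation}\label{eq:range}
 \E\Bigl[\sum_k\tau_k\max_PX_{i,k,P}\Bigr]\le300D .
\end{equation}

(a) Fix a scout $i$. Let $f(U)$ be the minimum total score of the other scouts when the usable set is $U$. Give each $y\in U$ the price $f(U-y)-f(U)\ge0$, and give removed spaces infinite price. Scout $i$ holds the space that minimizes its score plus the price, unless that minimum exceeds $3D$. The prices do not depend on its own draws.

Prices never decrease, because
\[
 f(U-y)+f(U-y')\le f(U)+f(U-y-y').
\]
To check this, take optimal matchings for $U$ and for $U-y-y'$. Exchange them along the alternating path that starts at $y$, if there is one. This path enters each later space along an edge of the second matching, so it avoids $y'$. The two results are feasible for $U-y$ and $U-y'$, and their total score is unchanged.

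Fix $k$ with $|\cP_k|\ge2$. Condition on everything except the variables $X_P=X_{i,k,P}$. At step $n$, let $v_n(P)$ be the least value of score plus price in part $P$, with the term $-\tau_kX_P$ left out. This is nondecreasing in $n$. Put
\[
 h_n=\min\Bigl\{3D,\ \min_P\bigl(v_n(P)-\tau_kX_P\bigr)\Bigr\}.
\]

Condition further on the scout choosing part $P$ at step $n$, and on the variables of the other parts. Let $\gamma$ be the margin by which $P$ beats all other options. By memorylessness, $\gamma$ stochastically dominates an exponential variable of mean $\tau_k$. Put $\delta=v_{n+1}(P)-v_n(P)$. The scout leaves $P$ only if $\gamma\le\delta$, and $h_{n+1}-h_n\ge\min\{\gamma,\delta\}$. Consequently,
\[
 \Pr[\text{the scout leaves }P]\le1-e^{-\delta/\tau_k}\le\frac{\E[h_{n+1}-h_n]}{\tau_k}.
\]
Sum over $n$ and remove the conditioning. By~\eqref{eq:range}, the expected total increase of $h_n$ is at most $303D$. The expected number of changes of part in $\cP_k$ is thus at most $303D/\tau_k$.

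Charge each move between garages to the first $k$ for which the part changes. The move has length at most $\Delta_{k-1}$. The first inequality of (R3) now bounds the scout's expected travel by $O(D)$.

(b) Let $\xi_y\ge0$ be the increase in the minimum total score when $y$ is removed. The final total is $8q\cdot3D$, so~\eqref{eq:range} gives $\E\sum_y\xi_y=O(qD)$.

Each removal changes the matching along one path from the removed space. A space that is held therefore stays held until its own removal. Fix all randomness except $\omega(y,\ell-s,\ell)$, and suppose that $y$ is held at its removal when this bit is shut. Opening the bit lowers the optimum just before the removal by at least $2^{-s}D$. It does not change the optimum just after. So $\xi_y\ge2^{-s}D$ when the bit is open, which has probability $2^{-s-1}$. Hence
\[
 \E[\xi_y]\ge2^{-s-1}\cdot2^{-s}D\cdot\Pr[\text{$y$ is held and its bit is shut}].
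\]
Summing over $y$ proves (b).
\end{proof}

\subsection{Counting the marked spaces}

Let $C_\ell$ be the number of spaces that are reserved for $\ell$ and are claimed by a higher level.

\begin{lemma}[Marked spaces]\label{lem:marked}
For every $\ell\ge1$, we have $\E[Z_\ell]\le5\,\E[C_\ell]+55\,\E[T_\ell]+5|E_{\ell-1}|$.
\end{lemma}

\begin{proof}
Fix a cluster $v$ that contains a request of $E_{\ell-1}$. Other clusters have no phases. Let $Z$ be the set of spaces marked in $v$, and let $Z^*$ consist of those reserved for $\ell$.

At a failure, each $j\in I$ has an unmatched scout in a maximum matching. All usable spaces in its search set are therefore matched. So fewer than $4q$ of the newly marked spaces are usable, and every other newly marked reserved space has been claimed by a higher level. If $Q$ is the total size of the failed phases in $v$ and $C_v$ is the contribution of $v$ to $C_\ell$, then
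\begin{equation}\label{eq:reserved}
 |Z^*|\le4Q+C_v .
\end{equation}

The set $Z$ depends on the reservations, so we cannot simply say that half of it is reserved. We use a union bound over its possible values. Record each failed phase by a triple $(q,I,n)$, where $I$ is written as a subset of $\{1,\dots,q\}$ and $n$ is the number of spaces marked.

Given the guide, the sequence $\eta$ of triples determines $Z$. Indeed, the current retired set and $q$ determine the snapshot. The snapshot and $I$ determine the newly retired garages. The marked spaces are the $n$ spaces at those garages that stay live longest, with ties broken by the fixed ordering. For each sequence $\eta$ that can occur, denote the resulting set by $Z_\eta$ and the sum of its sizes $q$ by $Q_\eta$.

Give a triple the weight $2^{-7q}(7/8)^n$. These weights sum to at most $\sum_{q\ge1}8\cdot2^{-6q}<1/2$. The product weights $2^{-7Q_\eta}(7/8)^{|Z_\eta|}$ of all finite sequences therefore sum to at most $2$.

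Spaces are reserved for $\ell$ independently, each with probability at least $1/2$. For each fixed $\eta$ this gives $\E[2^{-|Z_\eta^*|}]\le(3/4)^{|Z_\eta|}$. Thus
\[
 \E\Bigl[\sum_\eta2^{-7Q_\eta}\,(7/6)^{|Z_\eta|}\,2^{-|Z^*_\eta|}\Bigr]\le2 .
\]
Keep only the term of the sequence that actually occurs. Jensen's inequality and $\log_2(7/6)>1/5$ yield
\[
 \tfrac15\E|Z|\le\E|Z^*|+7\,\E[Q]+1 .
\]
Substitute~\eqref{eq:reserved} and sum over the at most $|E_{\ell-1}|$ relevant clusters.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radii}]
A space counted by $C_\ell$ was marked at some level $\ell+s$, or was held by a scout of that level while its bit $\omega(y,\ell,\ell+s)$ was shut. Lemma~\ref{lem:scouts}(b) gives
\[
 \sum_\ell D_\ell\E[C_\ell]
 \le\sum_{\ell'}D_{\ell'}\sum_{s\ge1}16^{-s}\bigl(\E[Z_{\ell'}]+O(4^s)\E[T_{\ell'}]\bigr)
 \le\frac1{15}\sum_\ell D_\ell\E[Z_\ell]+O(1)\sum_\ell D_\ell\E[T_\ell].
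\]
Insert this in Lemma~\ref{lem:marked}. The finite sum $\sum_\ell D_\ell\E[Z_\ell]$ reappears on the right with coefficient $1/3$. After moving it to the left, Lemmas~\ref{lem:guide}(d) and~\ref{lem:phases} show that it is $O(\kappa)W$.

Lemmas~\ref{lem:scouts}(a) and~\ref{lem:phases} also give $\sum_\ell\E[Y_\ell]\le O(\kappa)W$. By Lemma~\ref{lem:implementation}, the expected cost for fixed $u$ is at most $\OPT+O(\kappa)W$. Average over $u$ and use~\eqref{eq:W}.
\end{proof}

\subsection{Uniform radii and completion of the main proof}\label{sec:uniform}

\begin{lemma}\label{lem:uniform}
For $L=\max\{1,\Lambda\}$ there are $1$-admissible radii.
\end{lemma}

\begin{proof}
Define
\[
 \tilde\lambda_k=\sum_{i\ge0}2^{-i/2}\lambda_{k-i},\qquad\Gamma_k=2^k\tilde\lambda_k .
\]
Then $\tilde\lambda_k\le\Lambda$ and $\sum_k\tilde\lambda_k\le3.5\Lambda$. The sequence $\Gamma_k$ is zero for small $k$, is eventually positive, and satisfies $\Gamma_{k+1}\ge\sqrt2\,\Gamma_k$. For level $\ell$, let $k$ be the largest integer with $\Gamma_k\le32D_\ell$. Give every garage the radius $r=2^{k-4}$.

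Maximality of $k$ gives $32D_\ell<\Gamma_{k+1}=32r\tilde\lambda_{k+1}$. Thus $D_\ell/r<\tilde\lambda_{k+1}\le L$, which is (R1). The values $D_\ell$ grow by a factor of $16$, so the levels with the same $k$ contribute at most $\frac{16}{15}\tilde\lambda_{k+1}$ to the sum in (R2). That sum is therefore at most $4\Lambda$.

A search set has diameter at most $12r\le2^k$. Split it repeatedly, using the definition of the numbers $n_k$, until all parts are single garages. This gives partitions $\cP_i$ with $\Delta_i\le2^{k-i}$ and $\ln|\cP_i|\le\sum_{0\le a<i}\lambda_{k-a}$. With $\tau_i=2^{k-i/2}$,
\[
 \sum_i\frac{\Delta_{i-1}}{\tau_i}\le2\sum_{i\ge1}2^{-i/2}<5,\qquad
 \sum_i\tau_i\ln|\cP_i|\le\sum_{a\ge0}\lambda_{k-a}\sum_{i>a}2^{k-i/2}\le3\Gamma_k\le96D_\ell .
\]
This is (R3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\Lambda\ge\ln m\ge\ln2$, the value $L=\max\{1,\Lambda\}$ is allowed and is $O(\Lambda)$. Apply Theorem~\ref{thm:radii} with Lemma~\ref{lem:uniform}.
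\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graphs}]
In case (a), let $V(r)$ be the size of a ball of radius $r$ in $Y$. Within a set of diameter at most $2^k$, choose a maximal collection of centers with pairwise distances greater than $2^{k-2}$. Assigning each point to a nearest center gives parts of diameter at most $2^{k-1}$. The balls of radius $2^{k-3}$ around the centers are disjoint and lie in one ball of radius $2^{k+1}$. Hence $\lambda_k\le\ln V(2^{k+1})-\ln V(2^{k-3})$. Summing over $k$ gives $\Lambda\le4\ln|Y|$.

In case (b), balls grow at most exponentially, so $\lambda_k=O(2^k)$. Also, $\lambda_k=0$ if $k<0$ or if $2^{k-1}$ is at least the diameter. Thus $\Lambda=O(\log|Y|)$.

In a hypercube or a graph from (b), balls of radius $\varepsilon\log|Y|$ have at most $|Y|^{1/2}$ points for a small enough constant $\varepsilon>0$. Greedy packing gives $|Y|^{\Omega(1)}$ points whose pairwise distances are all $\Theta(\log|Y|)$. The lower bound for uniform metrics~\cite{mnp06} applies to these points with a constant-factor loss.
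\end{proof}

\subsection{Radii for an arbitrary metric}\label{sec:nonuniform}

\begin{lemma}\label{lem:nonuniform}
Let $L=\max\{1,\ln m\}$ and $s=\lceil\log_2L\rceil+2$. There are $s^2$-admissible radii.
\end{lemma}

\begin{proof}
Put $b(x,r)=\ln|B(x,r)|$ and $\varphi(x,r)=b(x,32r)-b(x,4r)$. Fix a level and write $D=D_\ell$. Let $r_0$ be the least power of two that is at least $D/L$. Define $r_\ell(j)$ to be the least power of two $r\in[r_0,D]$ with $r\,\varphi(j,r)>D/s^2$. If there is none, set $r_\ell(j)=D$. There are at most $s$ possible values, so (R1) holds.

Suppose that $r\in\cR_\ell(x)$, with witness $j$. Since $r<D$ and $d(x,j)\le3r$,
\[
 D/r<s^2\varphi(j,r)\le s^2\bigl(b(x,64r)-b(x,r)\bigr).
\]
For fixed $r$, the sum of $D_\ell/r$ over the relevant levels is at most twice the right side. Summing over powers of two $r$ gives at most $12s^2\ln m$, which proves (R2).

Let $S$ be a search set of radius $r$, so its diameter is at most $12r$. For each $\rho=r/2,r/4,\dots,r_0$, choose a maximal set of centers in $S$ with pairwise distances greater than $8\rho$. Partition $S$ by nearest center, and use $\tau=s\rho$. The parts have diameter at most $16\rho$. Finish with the partition into single garages and $\tau=r_0$. The first sum in (R3) is then at most $32+16$.

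The balls of radius $4\rho$ around the centers are disjoint. They all lie in $B(y,16r)$, where $y$ is the center whose ball is smallest. Since $r_\ell(y)=r$, the logarithm of the number of centers is at most
\[
 b(y,16r)-b(y,4\rho)\le\sum_{\rho\le\rho'\le r/2}\varphi(y,\rho')\le\frac{2D}{s^2\rho},
\]
where $\rho'$ ranges over powers of two. Each of these at most $s$ partitions contributes at most $2D/s$ to the second sum in (R3). The last partition contributes at most $r_0\ln m\le2D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Theorem~\ref{thm:radii} with Lemma~\ref{lem:nonuniform}.
\end{proof}

The factor $s^2$ enters only through the choice of radii. In Lemma~\ref{lem:uniform}, one growth profile bounds all garages, so offline cost anywhere near a search can pay for it. In a general metric, an augmenting path may lead into a region that is harder to search than the rest of the path. Our argument does not remove the resulting loss.

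\section{AI methodology}

An AI system developed the algorithm, the proofs, and the text of this paper, starting from~\cite{j26}. The proofs have not been checked by a human or by a proof assistant.

\end{document}
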